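# Gravitational collapse of pseudo-relativistic stars without symmetry

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove finite-time blowup, with no symmetry assumption, for the boson star equation, the Hartree–Fock and Hartree–Fock–Bogoliubov (HFB) equations at small coupling, and the gravitational relativistic Vlasov–Poisson system. There is a universal $\beta>0$ such that every solution with mass below $1+\beta$ times the Chandrasekhar mass, and with energy and momentum satisfying $E<-|P|$, blows up. A localized version gives an open set of collapsing data at every supercritical mass. We also prove blowup for spherically symmetric negative-energy solutions of the full HFB equation, at any mass and without angular momentum cutoff. This solves the problem left open by Hainzl, Lenzmann, Lewin and Schlein.

## 1. Introduction

### 1.1 The models

We work in $\mathbb R^3$. Let $p=-i\nabla$ (or the classical momentum), $\omega=\sqrt{p^2+m^2}$ with $m\ge0$, $\kappa>0$, and $V(x)=-|x|^{-1}+w(|x|)$. In Theorem 1 we take $w=0$. In Theorem 3 we assume, as in [HLLS], that for some $\epsilon>0$
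$$w\in C^1[0,\infty),\qquad s|w(s)|+(1+s^2)^{1+\epsilon}|w'(s)|\le C.\tag{1.1}$$

**(BS) The boson star equation** is
$$i\partial_tu=\omega u+\kappa(V*|u|^2)u .$$
States and initial data are functions $u\in H^{1/2}$. We put $\gamma=|u\rangle\langle u|$.

**(HFB) The Hartree–Fock–Bogoliubov equation** is $i\partial_t\Gamma=[F,\Gamma]$, where
$$\Gamma=\begin{pmatrix}\gamma&\alpha\\ \alpha^*&1-\bar\gamma\end{pmatrix},\qquad F=\begin{pmatrix}H&\Pi\\ \Pi^*&-\bar H\end{pmatrix},$$
$$H=\omega+\kappa V*\rho-\kappa V(x-y)\gamma(x,y),\qquad \Pi(x,y)=\kappa V(x-y)\alpha(x,y).$$
A state is a pair of operators on $L^2(\mathbb R^3;\mathbb C)$ with $\alpha^T=-\alpha$, $0\le\Gamma\le1$ and $\operatorname{Tr}(1+|p|)\gamma<\infty$. It satisfies $\gamma^2+\alpha\alpha^*\le\gamma$. Initial data are states with $\operatorname{Tr}(1-\Delta)\gamma<\infty$. The Hartree–Fock equation is the case $\alpha=0$.

**(VP) The relativistic Vlasov–Poisson system**, with $m>0$, is
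$$\partial_tf+\frac p\omega\cdot\nabla_xf-\kappa\nabla(V*\rho)\cdot\nabla_pf=0 .$$
States are functions $0\le f\le1$ with $\iint(1+|p|)f<\infty$. Initial data are states in $C_c^1$.

Write $\langle O\rangle=\operatorname{Tr}(O\gamma)$, or $\iint Of$ for (VP). The density is $\rho(x)=\gamma(x,x)$, or $\int f\,dp$. The pair density is $\rho_2=\rho\otimes\rho$ for (BS) and (VP), and $\rho_2=\rho\otimes\rho-|\gamma(x,y)|^2+|\alpha(x,y)|^2$ for (HFB). Set
$$N=\int\rho,\qquad P=\langle p\rangle,\qquad K=\langle|p|\rangle,\qquad U=\frac\kappa2\iint\frac{\rho_2}{|x-y|},\qquad E=\langle\omega\rangle-U+\frac\kappa2\iint w\rho_2 .$$
In all cases $\rho_2\ge0$ and $\iint\rho_2\le N^2+N$.

The *Chandrasekhar mass* $N_c$ is defined by
$$\Lambda(n)=\sup\{U/K:\ \text{states with }0<N\le n\},\qquad N_c=\sup\{n:\Lambda(n)\le1\}.$$
For (BS) with $\kappa=1$ it is the mass of the ground state, and solutions with $N<N_c$ are global [Le].

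Let $K_0$ be the initial value of $K$, and $T$ the maximal existence time. *Blowup* means $T<\infty$. In that case $K$ is unbounded on $[0,T)$ for (BS) and (HFB), by [Le] and Proposition 6 below. For (VP) the momentum support is unbounded [GS].

### 1.2 Previous results

Glassey and Schaeffer [GS] proved blowup for spherically symmetric solutions of (VP) with $E<0$. Lemou, Méhats and Raphaël [LMR] constructed self-similar blowup that is stable under spherically symmetric perturbations.

Fröhlich and Lenzmann proved blowup for radial $C_c^\infty$ data of (BS) with $E<0$ [FL1], and for spherically symmetric Hartree systems [FL2]. Hainzl and Schlein [HS] added the exchange term. Hainzl, Lenzmann, Lewin and Schlein [HLLS] treated infinite rank and $w\ne0$. With pairing, they could prove blowup only after inserting an angular momentum cutoff into the equation.

All these results assume spherical symmetry. Lenzmann and Lewin asked for blowup with pairing, and without symmetry, in [LL1, Remark 14]. In [LL2] they call the existence of nonradial blowup for (BS) "a major open problem". To our knowledge both questions have remained open. The recent blowup theorems for the half-wave equation [Pa], the fractional NLS [ND] and the Zakharov system [Liu] also assume even or radial data.

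### 1.3 New results

**Theorem 1 (collapse without symmetry).** *Let $w=0$, $M\ge2$ and $0<\nu\le1$. There are $\beta\in(0,1)$ and $\kappa_0,C_0>0$, depending only on $M$ and $\nu$, with the following property. Take an initial datum for (BS), for (VP), or for (HFB) with $\kappa\le\kappa_0$. Suppose that*
$$\mathsf e:=-E-\nu|P|>0,\qquad\text{and put}\quad r=C_0\,\kappa N^2K_0/\mathsf e^2 .$$

*(a) If $N<(1+\beta)N_c$, then $T\le r$.*

*(b) More generally, $T\le r$ if $N\le MN_c$ and*
$$\sup_{a,a'\in\mathbb R^3}\int_{B(a,r)\cup B(a',r)}\rho|_{t=0}<(1+\beta)N_c .\tag{1.2}$$

Small $\kappa$ is the physical regime for fermions: $\kappa\approx10^{-38}$ for neutrons.

**Corollary 2 (stable collapse at every supercritical mass).** *Let $w=0$ and $s>1$. For (HFB), let $\kappa$ be small enough depending on $s$. Among initial data of mass $sN_c$, those that blow up have nonempty interior in the energy topology.*

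The energy topology is that of $H^{1/2}$ for (BS), of the space $\mathcal X_{\rm HFB}$ of [HLLS] for (HFB), and of $L^1((1+|p|)\,dx\,dp)$ for (VP).

**Theorem 3 (HFB without cutoff).** *Let $0<\kappa<3/2$, let $w$ satisfy (1.1), and put $w_*=\sup_s(w(s)+sw'(s))_-$. Let $(\gamma_0,\alpha_0)$ be an initial datum for (HFB) whose kernels are invariant under simultaneous rotations of $x$ and $y$. If*
$$E<-\frac\kappa2\,w_*(N^2+N),$$
*then $T<\infty$ and $\int_0^TK\,dt=\infty$. If $\alpha_0=0$, this holds for all $\kappa>0$.*

This is Theorem 4 of [HLLS], with the same energy condition, but for the full equation and with no spatial moment assumption. The range of $\kappa$ contains their range $\kappa<4/\pi$.

We do not claim that $E<0$ alone forces blowup for nonsymmetric data of arbitrary mass, and we do not compute $\beta$.

### 1.4 Method

The earlier proofs show that a positive quantity such as $\langle x\cdot\omega x\rangle$ would become negative. This needs pointwise bounds on the force, which come from symmetry. We instead use a localized virial, in the tradition of [OT, BHL], with three features.

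1. The weight vanishes exactly to first order at its centre. The localization errors are then controlled by the mass, while the virial is controlled by the term that makes it decrease.
2. The radius shrinks to zero in finite time. The virial stays below a negative constant, although it would tend to zero if the solution remained regular.
3. The centre follows the core of the star. A version of Banica's phase-modulation argument [Ba] shows that the core moves slowly.

## 2. Preliminaries

We work with *regular solutions*: $H^1$ solutions of (BS), the solutions of (HFB) constructed in Section 6, and classical compactly supported solutions of (VP).

This suffices for $H^{1/2}$ data in (BS). Our strict hypotheses are open in $H^{1/2}$, also at fixed mass, and our bound on $T$ is continuous. By [Le], $T$ is lower semicontinuous on $H^{1/2}$, and $H^1$ regularity persists up to time $T$.

The inner product $(\cdot,\cdot)$ is antilinear in its first argument. We use Hardy's inequality $|x|^{-2}\le4p^2$ and Kato's inequality $|x|^{-1}\le\frac\pi2|p|$.

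**Balance laws.** Let $j$ be the momentum density. Thus $j=\sum_k\operatorname{Im}\bar u_k\nabla u_k$ if $\gamma=\sum_k|u_k\rangle\langle u_k|$, and $j=\int pf\,dp$ for (VP). Put $A_Y=\frac12(Y\cdot p+p\cdot Y)$. Regular solutions conserve $N,E,P$. For real bounded Lipschitz $\phi$ and $Y$ they satisfy
$$\frac d{dt}\int\phi\rho=\langle i[\omega,\phi]\rangle,\tag{2.1}$$
$$\frac d{dt}\int Y\cdot j=\langle i[\omega,A_Y]\rangle-\frac\kappa2\iint(Y(x)-Y(y))\cdot\nabla V(x-y)\,\rho_2 .\tag{2.2}$$
Commutators are understood as quadratic forms on $H^1$. For (VP) they stand for $\nabla\phi\cdot p/\omega$ and $p\cdot(\nabla Y)p/\omega$. These identities are standard for (BS) and (VP), and are proved for (HFB) in Section 6.

We also use Calderón's commutator estimate (see [HLLS, Lemma 2] and [LL2]):
$$\|[\omega,\phi]\|\le C\|\nabla\phi\|_\infty .\tag{2.3}$$
By scaling, $C$ is independent of $m$.

**Localized states.** Let $\zeta$ be Lipschitz with $|\zeta|\le1$. Then $\zeta u$, $(\zeta\gamma\bar\zeta,\ \zeta(x)\zeta(y)\alpha)$ and $|\zeta|^2f$ are again states. For (HFB), put $\mathcal Z=\operatorname{diag}(\zeta,\bar\zeta)$. The new matrix and its complement are
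$$\mathcal Z\Gamma\mathcal Z^*+\operatorname{diag}(0,1-|\zeta|^2)\ge0,\qquad \mathcal Z(1-\Gamma)\mathcal Z^*+\operatorname{diag}(1-|\zeta|^2,0)\ge0 .$$
The new pair density is $|\zeta(x)\zeta(y)|^2\rho_2$. Writing $K[\zeta]$ and $U[\zeta]$ for the energies of the localized state, we have
$$U[\zeta]\le\Lambda\Big(\int|\zeta|^2\rho\Big)K[\zeta].\tag{2.4}$$
If $\xi=(\chi_a)$ takes values in a real Hilbert space $L^2(d\mu(a))$, we put $K[\xi]=\int K[\chi_a]\,d\mu$.

**Localized kinetic energy.** By [LiLo, Theorem 7.12],
$$(u,(\omega-m)u)=\frac12\iint k_m(x-y)|u(x)-u(y)|^2,\qquad 0\le k_m(z)\le\pi^{-2}|z|^{-4}.\tag{2.5}$$
Expanding the square gives the usual localization formula (compare [LY]):
$$(\xi u,\omega\xi u)-\operatorname{Re}(|\xi|^2u,\omega u)=\frac12\iint k_m(x-y)|\xi(x)-\xi(y)|^2\operatorname{Re}\bar u(x)u(y).\tag{2.6}$$

**Antisymmetric functions.** An odd function of $z\in\mathbb R^3$ has no component of angular momentum zero, so on odd functions $-\Delta_z\ge(\frac14+2)|z|^{-2}$. Take $z=x-y$ and $p_z=(p_x-p_y)/2$. For antisymmetric $g(x,y)$ this gives the first of
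$$\big\||x-y|^{-1}g\big\|\le\tfrac13\big\|(|p_x|+|p_y|)g\big\|,\qquad (g,|x-y|^{-1}g)\le\tfrac23(g,|p_x|g).\tag{2.7}$$
The second follows by operator monotonicity of the square root on the antisymmetric subspace.

## 3. A virial with moving centre and shrinking radius

Given $\delta\in(0,1]$, fix a concave nondecreasing $h_1\in C^\infty[0,\infty)$ with
$$h_1(0)=0,\qquad h_1=1\text{ on }[1,\infty),\qquad sh_1'(s)\le\delta .$$
For example, take $h_1'(s)=c\psi(s)/(s+s_0)$, where $\psi$ is a smooth nonincreasing cutoff equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$. The normalizing constant $c$ tends to $0$ with $s_0$.

Concavity gives $sh_1'\le h_1$ and $\min(s,1)\le h_1\le C\min(s,1)$. In this section, constants depend only on $h_1$ unless stated otherwise.

For a centre $X$ and a radius $R>0$, define
$$h(x)=h_1\Big(\frac{|x-X|}R\Big),\qquad Y(x)=(x-X)(1-h(x)),$$
$$\mathcal A=\int Y\cdot j,\qquad \mathcal K=K[\sqrt h],\qquad \mathcal U=\frac\kappa2\iint\frac{\min(h(x),h(y))}{|x-y|}\rho_2 .$$
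With $s=|x-X|/R$ and $n=(x-X)/|x-X|$,
$$\nabla Y=(1-h)I-sh_1'(s)\,n\otimes n .\tag{3.1}$$

**Lemma 4.** *The following hold for every $\gamma\ge0$ with $\operatorname{Tr}(1-\Delta)\gamma<\infty$, and for every (VP) state.*

*(a) $\langle i[\omega,A_Y]\rangle\le\langle\omega\rangle-\mathcal K+CN/R$.*

*(b) If a vector field $g$ satisfies $|g|+|x-X||\nabla g|\le1$, then $|\int g\cdot j|\le CK$ and $|\int hg\cdot j|\le C\mathcal K$.*

*(c) Let $\xi$ be Hilbert-space valued, with $|\xi|^2\le\vartheta h$ for some $\vartheta<1$, and $|\nabla\xi|^2\le C'/(R^2h)$. Then $K[\xi]\le\mathcal K+C_{\vartheta,C'}N/R$.*

*Proof.* For (VP) all three statements follow from pointwise inequalities, using (3.1) for (a). In the quantum case, linearity, translation and scaling reduce us to $\gamma=|u\rangle\langle u|$ with $u\in H^1$, $X=0$ and $R=1$. All estimates below are uniform in $m$.

Suppose first that $|\xi|^2\le Ch$ and $|\nabla\xi|^2\le C/h$. Put $d=\min(1,\max(|x|,|y|))$. Then $|\xi(x)-\xi(y)|^2\le C|x-y|^2/d$: use the gradient bound if $|x-y|\le d/2$, and the size bound otherwise. Since $\xi$ is also bounded,
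$$k_m(x-y)|\xi(x)-\xi(y)|^2\le\frac{C}{|x|^{1/2}|x-y|^2|y|^{1/2}}+C\,\frac{\min(1,|x-y|^2)}{|x-y|^4}.$$
The first term is a multiple of the kernel of $|x|^{-1/2}|p|^{-1}|x|^{-1/2}$, which is bounded by Kato's inequality. The second is an integrable convolution kernel. Hence (2.6) gives
$$\big|(\xi u,\omega\xi u)-\operatorname{Re}(|\xi|^2u,\omega u)\big|\le C\|u\|^2.\tag{3.2}$$

(c) Both $\sqrt h$ and the pair $(\xi,\sqrt{h-|\xi|^2})$ satisfy the assumptions of (3.2), and both have squared length $h$. Apply (3.2) to each with $m=0$, and discard $K[\sqrt{h-|\xi|^2}]\ge0$.

(b) Multiplication by $g$ is bounded on $L^2$ and, by Hardy's inequality, on $\dot H^1$. By interpolation it is bounded on $\dot H^{1/2}$. Thus $|\int g\cdot\operatorname{Im}\bar u\nabla u|\le C\|u\|_{\dot H^{1/2}}^2$. For the second bound, apply this to $\sqrt h\,u\in H^1$, whose momentum density is $hj$.

(a) We use the resolvent representation, as in [BHL]. Put $G_\lambda=(\omega^2+\lambda)^{-1}$ and $u_\lambda=G_\lambda u$. Then
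$$\omega=\frac1\pi\int_0^\infty\lambda^{-1/2}(1-\lambda G_\lambda)\,d\lambda=\frac2\pi\int_0^\infty\lambda^{1/2}\omega^2G_\lambda^2\,d\lambda .$$
The first formula and $i[p^2,A_Y]=2p\cdot(\nabla Y)p-\frac12\Delta\operatorname{div}Y$ give
$$(u,i[\omega,A_Y]u)=\frac2\pi\int_0^\infty\lambda^{1/2}\int\Big(\nabla\bar u_\lambda\cdot(\nabla Y)\nabla u_\lambda-\tfrac14(\Delta\operatorname{div}Y)|u_\lambda|^2\Big)dx\,d\lambda .$$
The functions $1-h$ and $\operatorname{div}Y$ are smooth compactly supported functions of $|x|$. Their distributional Laplacians are therefore bounded by $C/|x|$. Using $\nabla Y\le(1-h)I$ and integrating by parts, we bound the inner integral by
$$\operatorname{Re}((1-h)u_\lambda,\omega^2u_\lambda)+C(u_\lambda,|x|^{-1}u_\lambda).$$
By Kato's inequality, the second term contributes at most $C(u,|p|\omega^{-1}u)\le C\|u\|^2$.

In the first term, write
$$(1-h)u_\lambda=G_\lambda(1-h)u-G_\lambda[p^2,h]u_\lambda .$$
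The first summand contributes exactly $\operatorname{Re}((1-h)u,\omega u)$. Hardy's inequality gives $\|[p^2,h]u_\lambda\|\le C\|\nabla u_\lambda\|$, so the second summand contributes at most
$$C\Big(\int_0^\infty\|\nabla u_\lambda\|^2d\lambda\Big)^{1/2}\Big(\int_0^\infty\lambda\|\omega^2G_\lambda^2u\|^2d\lambda\Big)^{1/2}\le C\|u\|^2 .$$
Finally, (3.2) and $\omega\ge|p|$ give $\operatorname{Re}(hu,\omega u)\ge\mathcal K-C\|u\|^2$. ∎

Put
$$E_\delta=E+\frac\kappa2(N^2+N)\big(w_*+\delta\|sw'\|_\infty\big).$$
Thus $E_\delta=E$ when $w=0$.

**Proposition 5 (blowup criterion).** *For $\theta\in[0,1)$ there are $v_0\in(0,1]$ and $C_1,C_2$, depending only on $\theta$ and $h_1$, with the following property. Let $\mathsf e>0$, $0<v\le v_0$ and $Z\ge N+\kappa(N^2+N)$. Suppose a regular solution exists on $[0,t_*]$, and there is a Lipschitz curve $X(t)$ such that:*

*(i) $|\dot X|\le v$ and $E_\delta-\dot X\cdot P\le-\mathsf e$ almost everywhere;*

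*(ii) $2\mathcal U\le\theta\mathcal K+Z/R$ at every time $t$, for the centre $X(t)$ and all $0<R\le R_0:=C_1Z/\mathsf e$.*

*Then*
$$t_*\le C_2\,\frac Z{\mathsf e}\Big(\frac{K_0}{\mathsf e}+\frac1v\Big).$$

*Proof.* Let $R(t)\in(0,R_0]$ be Lipschitz with $|\dot R|\le v$. Form $\mathcal A(t)$ with centre $X(t)$ and radius $R(t)$. It is locally Lipschitz, and its derivative is the right side of (2.2) plus $\int\partial_tY\cdot j$.

*The force term.* Put
$$q(x,y)=\frac{(Y(x)-Y(y))\cdot(x-y)}{|x-y|^2}.$$
Integrate (3.1) along the segment $[x,y]$, on which $h\le\max(h(x),h(y))$. This gives
$$-\delta\le q\le1,\qquad 1-q\le2\max(h(x),h(y))\le2\min(h(x),h(y))+C|x-y|/R .$$
Since $sw(s)=\int_0^s(w+s'w')\,ds'$, we have $w\ge-w_*$. Hence $w+qsw'\ge-w_*$ for $q\in[0,1]$, and $w+qsw'\ge-w_*-\delta\|sw'\|_\infty$ for $q\in[-\delta,0]$.

With $s=|x-y|$, the force term in (2.2) equals
$$-U+\frac\kappa2\iint w\rho_2+\frac\kappa2\iint\frac{1-q}{s}\rho_2-\frac\kappa2\iint(w+qsw')\rho_2 .$$
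Together with Lemma 4(a), this bounds the right side of (2.2) by
$$E_\delta-\mathcal K+2\mathcal U+CZ/R .$$

*The motion of the weight.* In the notation of (3.1),
$$\partial_tY=-\dot X+hg,\qquad g=\dot X+\frac{sh_1'(s)}{h_1(s)}\,(n\cdot\dot X+s\dot R)\,n .$$
The function $s/h_1(s)$ is smooth on $[0,\infty)$. Lemma 4(b) therefore gives
$$\int\partial_tY\cdot j\le-\dot X\cdot P+Cv\mathcal K .$$
Since $Y/R=s(1-h_1)n=h\cdot\frac{s(1-h_1)}{h_1}n$, it also gives
$$|\mathcal A|\le CR\,K,\qquad|\mathcal A|\le CR\,\mathcal K.\tag{3.3}$$

Choose $v_0$ with $Cv_0\le(1-\theta)/2$. By (i), (ii) and (3.3), there are $C_1,c>0$ such that
$$\dot{\mathcal A}\le-\mathsf e+\frac{C_1Z/2-c|\mathcal A|}{R}\qquad\text{a.e.}\tag{3.4}$$

*First stage.* Keep $R=R_0$. Then $\dot{\mathcal A}\le-\mathsf e/2$, while $|\mathcal A(0)|\le CR_0K_0$. Hence $\mathcal A(t_1)\le-C_1Z/c$ at
$$t_1=\frac2{\mathsf e}\Big(CR_0K_0+\frac{C_1Z}c\Big),$$
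provided that $t_1\le t_*$.

*Second stage.* Suppose $t_*\ge t_2:=t_1+R_0/v$. On $[t_1,t_2)$ take $R(t)=v(t_2-t)$. By (3.4), $\dot{\mathcal A}<0$ whenever $\mathcal A\le-C_1Z/(2c)$. So $\mathcal A\le-C_1Z/c$ throughout $[t_1,t_2)$.

But $K$ is bounded on $[0,t_*]$, so (3.3) forces $\mathcal A(t)\to0$ as $t\to t_2$. This contradiction shows that $t_*<t_2$, which is the claimed bound. ∎

## 4. Proof of Theorem 3

Choose $\delta$ so small that $\mathsf e:=-E_\delta>0$, and take $X\equiv0$. Spherical symmetry persists by uniqueness. We verify condition (ii) for all $R>0$, using $\rho_2\le\rho\otimes\rho+|\alpha|^2$.

Newton's theorem gives $|x|^{-1}*\rho\le N/|x|$. Since $h\le C|x|/R$, the term $\rho\otimes\rho$ contributes at most $C\kappa N^2/R$ to $2\mathcal U$. If $\alpha=0$, this already proves (ii).

For the pairing term, put
$$g(x,y)=\min(h(x),h(y))^{1/2}\alpha(x,y).$$
This function is antisymmetric. By (2.7), the pairing term contributes at most $\frac{2\kappa}3(g,|p_x|g)$ to $2\mathcal U$.

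Fix $\vartheta\in(2\kappa/3,1)$. For each $y$, apply Lemma 4(c) to the function $\alpha(\cdot,y)$, with $\xi=(\vartheta\min(h,h(y)))^{1/2}$. The constants are uniform in $y$. Integrating in $y$ and using $\alpha\alpha^*\le\gamma$, we obtain
$$\vartheta\,(g,|p_x|g)\le\mathcal K+C_\vartheta N/R .$$

Thus (ii) holds with $\theta=2\kappa/(3\vartheta)<1$ and a constant $Z$ independent of time. Proposition 5 gives $T<\infty$, and Proposition 6 gives $\int_0^TK\,dt=\infty$. ∎

The estimate for $\rho\otimes\rho$ also shows that every radial $H^{1/2}$ solution of (BS) with $w=0$ and $E<0$ blows up.

## 5. Proof of Theorem 1

It suffices to prove (b). Fix $h_1$ with $\delta=1$.

### Normalization and parameters

By scaling, $\Lambda(sN_c)=s$ for (BS) and $\Lambda(sN_c)=s^{2/3}$ for (VP).

For (HFB) we use [LL1, Proposition 2.1]. It states that, for $\kappa<4/\pi$, the energy at mass $n$ is bounded below exactly when $n\le\lambda^{\rm HFB}(\kappa)$, and that $\lambda^{\rm HFB}(\kappa)\sim(\tau_c/\kappa)^{3/2}$ as $\kappa\to0$, with a universal $\tau_c>0$. By dilation, $N_c=\lambda^{\rm HFB}(\kappa)$. Since $\Lambda(n)/\kappa$ does not depend on $\kappa$, it is asymptotic to $n^{2/3}/\tau_c$ as $n\to\infty$. Therefore
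$$\Lambda(sN_c)\to s^{2/3}\quad\text{as }\kappa\to0,\text{ for each }s>0.\tag{5.1}$$

For (BS) we may assume $N=1$, by multiplying $u$ by a constant and changing $\kappa$. For (VP) we may assume $N=1$, by rescaling $(t,x)$ and changing $\kappa$. The statement of the theorem is invariant under these changes.

Since $E<0$, we have $N\ge N_c$. So in all three models
$$N\ge1,\qquad N_c\le N\le MN_c,\qquad b:=\kappa N^2\asymp N^{4/3},\qquad N+\kappa(N^2+N)\le Cb,$$
and $\gamma\le1$ or $f\le1$. From now on, unlabelled constants depend only on $M$.

Let $v=\min(\nu,v_0)$, with $v_0$ from Proposition 5 for $\theta=\frac12$. We choose further parameters in this order:

- $\varepsilon\le\frac18$, small depending on $v$ and $M$;
- $L\ge1$, large depending on $\varepsilon$ and $M$;
- $\beta=\varepsilon/L$;
- $\kappa_0$ small;
- $C_0$ large.

By (5.1), the choice of $\kappa_0$ ensures
$$\begin{gathered}\Lambda(3\varepsilon N_c)\le C\varepsilon^{2/3},\qquad\Lambda((1-\varepsilon)N_c)\le1-\varepsilon/2,\\ \Lambda((1+2\beta)N_c)\le1+2\beta,\qquad\Lambda(MN_c)\le M.\end{gathered}\tag{5.2}$$
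These bounds hold automatically for (BS) and (VP). At all times,
$$K\le\langle\omega\rangle\le U,\qquad\mathsf e\le U\le MK.\tag{5.3}$$

Put
$$t_*=\sqrt{C_0}\;bK_0/\mathsf e^2,\qquad\ell(t)=Lb/U(t).$$
By (5.3), taking $C_0$ large makes $t_*/r$, $b/(\mathsf e r)$ and $\sup_t\ell(t)/r$ as small as we wish. We assume $T>t_*$ and derive a contradiction. All times below lie in $[0,t_*]$.

### Step 1. A localized Chandrasekhar inequality

Consider any state of mass $N$. For $\ell>0$ let $n_\ell=\sup_a\int_{B(a,\ell)}\rho$. We claim that, for $0<\eta<1$,
$$(1-\eta)U\le\Lambda(n_\ell)K+C_\eta b/\ell .\tag{5.4}$$

Take a cutoff $0\le\chi\le1$ supported in $B(0,\ell)$, equal to $1$ on $B(0,(1-\eta/6)\ell)$, with $|\nabla\chi|\le C_\eta/\ell$. Put $\chi_a=\chi(\cdot-a)$ and $d\mu=da/\|\chi\|_2^2$. Then $\int\chi_a^2\,d\mu=1$. Formula (2.6) and Schur's test give
$$\int K[\chi_a]\,d\mu\le K+C_\eta N/\ell .$$
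For (VP) there is no error term.

If $|x-y|\le\eta\ell/6$, then
$$\int\chi_a(x)^2\chi_a(y)^2\,d\mu\ge(1-\eta/3)^3\ge1-\eta .$$
The remaining pairs contribute at most $C_\eta b/\ell$ to $U$. Hence $(1-\eta)U\le\int U[\chi_a]\,d\mu+C_\eta b/\ell$. Now (2.4) and $\Lambda(n_\ell)\le M$ give (5.4).

### Step 2. The core

Apply (5.4) with $\eta=\varepsilon/8$ and $\ell=\ell(t)$, and choose $L\ge8C_\eta/\varepsilon$. Since $K\le U$, we get $\Lambda(n_\ell)\ge1-\varepsilon/4$. By (5.2), there is a ball $B_t=B(x_t,\ell(t))$ with
$$\int_{B_t}\rho_t\ge(1-\varepsilon)N_c.\tag{5.5}$$
No regularity of $t\mapsto x_t$ is needed.

Next apply (2.1) and (2.3) to a $(2/r)$-Lipschitz cutoff that equals $1$ on two balls of radius $r/2$ and vanishes outside their doubles. By (1.2), the two balls together contain mass at most
$$(1+\beta)N_c+CNt_*/r\le(1+2\beta)N_c .$$
Consequently $n_{r/2}\le(1+2\beta)N_c$. Also, for every $a$,
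$$\int_{(B(a,r/2)\cup B(x_t,r/2))\setminus B_t}\rho_t\le3\varepsilon N_c.\tag{5.6}$$

### Step 3. Mass moves slowly

We claim that every $1$-Lipschitz $\phi$ supported in a ball $B(a,r/2)$ satisfies
$$|\langle i[\omega,\phi]\rangle|\le C\sqrt\varepsilon\,N.\tag{5.7}$$

Fix $t$ and write $\ell=\ell(t)$. Let $0\le\psi\le1$ be $\ell^{-1}$-Lipschitz, equal to $1$ on $B_t$ and to $0$ outside $2B_t=B(x_t,2\ell)$. Put
$$\phi_1=(\phi-\phi(x_t))\psi,\qquad\phi_2=\phi-\phi_1 .$$
Both functions are $4$-Lipschitz.

*The part $\phi_2$.* It is constant on $B_t$ and vanishes on $O=(B(a,r/2)\cup B(x_t,r/2))^c$. The remaining region has mass at most $3\varepsilon N_c$, by (5.6). This proves the bound for $\phi_2$ in the case (VP).

In the quantum case, $J=i[\omega,\phi_2]$ has norm at most $C$ by (2.3), and $1_{B_t}J1_{B_t}=1_OJ1_O=0$. Its kernel is bounded by $C|x-y|^{-3}$, so
$$\|1_{B_t}J1_O\|_{\rm HS}\le C(\ell/r)^{3/2}\le\sqrt\varepsilon .$$
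Every other block involves the region in (5.6). By Cauchy–Schwarz, it contributes at most $C\sqrt{\varepsilon N_cN}$. Hence $|\langle J\rangle|\le C\sqrt\varepsilon N$.

*The part $\phi_1$.* For $\tau\in\mathbb R$, modify the state by $\zeta=e^{i\tau\phi_1}$. For (VP), use $f(x,p-\tau\nabla\phi_1(x))$ instead. The result is a state with the same $\rho$ and $U$. Let $\Phi(\tau)$ be its value of $\langle\omega\rangle$. Then $\Phi'(0)=\langle i[\omega,\phi_1]\rangle$.

Apply (5.4) to this state, with $\eta=\beta$ and radius $r/2$. For $C_0$ large, the error term is at most $\beta\mathsf e\le\beta U$. So $(1-2\beta)U\le(1+2\beta)\Phi(\tau)$, and by (5.3)
$$\Phi(\tau)\ge\Phi(0)-4\beta U\qquad\text{for all }\tau.\tag{5.8}$$

Next we show that
$$|\Phi''(\tau)|\le C\ell N^{2/3}.\tag{5.9}$$
In the quantum case, (2.5) gives
$$|\Phi''(\tau)|\le\iint k_m(x-y)(\phi_1(x)-\phi_1(y))^2|\gamma(x,y)|\le C\iint_{x\in2B_t}\frac{|\gamma(x,y)|}{|x-y|^2}.$$
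On $|x-y|\le d$, use $2|\gamma(x,y)|\le\rho(x)+\rho(y)$. On $|x-y|>d$, use Cauchy–Schwarz and $\operatorname{Tr}\gamma^2\le N$. The result is $CdN+C(\ell^3N/d)^{1/2}$, and $d=\ell N^{-1/3}$ gives (5.9).

For (VP), the bound $f\le1$ gives
$$|\Phi''(\tau)|\le C\int_{2B_t}\int\frac{f}{|p+\tau\nabla\phi_1|}\,dp\,dx\le C\int_{2B_t}\rho^{2/3}\le C\ell N^{2/3}.$$

By (5.8), (5.9) and Taylor's formula, the polynomial $4\beta U+\Phi'(0)\tau+C\ell N^{2/3}\tau^2$ is nonnegative. Its discriminant gives
$$|\Phi'(0)|^2\le C\beta\,U\ell\,N^{2/3}=C\beta L\,bN^{2/3}\le C\varepsilon N^2 .$$
This proves (5.7).

### Step 4. A slow curve through the core

For two times $t,t'$, put
$$d=\min(\operatorname{dist}(B_t,B_{t'}),\,r/4),\qquad\phi=(d-\operatorname{dist}(\cdot,B_t))_+ .$$
The function $\phi$ is supported in $B(x_t,r/2)$, equals $d$ on $B_t$, and vanishes on $B_{t'}$. Use (5.5) at time $t$, (5.6) at time $t'$, and (2.1) with (5.7) in between:
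$$(1-4\varepsilon)N_c\,d\le\int\phi\rho_t-\int\phi\rho_{t'}\le C\sqrt\varepsilon N|t-t'| .$$
For $\varepsilon$ small this gives $d\le\frac v2|t-t'|<r/4$. Hence
$$|x_t-x_{t'}|\le\ell(t)+\ell(t')+\tfrac v2|t-t'|.\tag{5.10}$$

Define the coordinates of $X$ by
$$X_i(t)=\inf_{t'}\Big\{(x_{t'})_i+\ell(t')+\tfrac v2|t-t'|\Big\}.$$
Each $X_i$ is $\frac v2$-Lipschitz, and (5.10) gives $|X_i(t)-(x_t)_i|\le\ell(t)$. Therefore
$$|\dot X|\le v,\qquad B_t\subset B(X(t),3\ell(t)).$$
Condition (i) of Proposition 5 holds, because $E-\dot X\cdot P\le E+\nu|P|=-\mathsf e$.

### Step 5. The potential energy outside the core

Fix $t$, translate so that $X(t)=0$, and let $0<R\le r$. We prove that
$$2\mathcal U\le\tfrac12\mathcal K+CLb/R.\tag{5.11}$$
If $R\le\ell$, this follows from $\mathcal U\le U=Lb/\ell$. So assume $R>\ell$.

Put $d(x)=\min(|x|,R)$, so that $h\asymp d/R$. Take a smooth cutoff $0\le\chi\le1$, equal to $1$ on $B(0,\frac14)$ and supported in $B(0,\frac12)$. Define
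$$\chi_a(x)=\chi\Big(\frac{x-a}{d(a)}\Big),\qquad d\mu(a)=\frac{da}{R\,d(a)^2}.$$
If $\chi_a(x)\ne0$, then $d(a)\asymp d(x)$ and $|a-x|\le d(x)$. Hence
$$\int\chi_a^2\,d\mu\le Ch,\qquad\int|\nabla\chi_a|^2\,d\mu\le\frac C{R^2h}.$$
Lemma 4(c), applied to a small constant multiple of $(\chi_a)$, gives
$$\int K[\chi_a]\,d\mu\le C\mathcal K+CN/R.\tag{5.12}$$

If $|x-y|\le d(x)/10$, then $\chi_a(x)=\chi_a(y)=1$ for all $a\in B(x,d(x)/10)$. For such pairs, $\int\chi_a(x)^2\chi_a(y)^2\,d\mu\ge c\,h(x)$. For all other pairs, $h(x)/|x-y|\le C/R$. Thus
$$\mathcal U\le C\int U[\chi_a]\,d\mu+Cb/R .$$

The set $\{|a|\le6\ell\}$ has $\mu$-measure at most $C\ell/R$. It contributes at most $C\ell U/R=CLb/R$.

If $|a|>6\ell$, the support of $\chi_a$ misses $B_t$ and lies in $B(a,r/2)$. By (5.6), (2.4) and (5.2), $U[\chi_a]\le C\varepsilon^{2/3}K[\chi_a]$. With (5.12), we conclude that
$$\mathcal U\le C\varepsilon^{2/3}\mathcal K+CLb/R .$$
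This is (5.11) for small $\varepsilon$.

### Conclusion

Apply Proposition 5 with $\theta=\frac12$ and $Z=CLb$. For $C_0$ large we have $R_0\le r$, so (5.11) gives condition (ii). Using $\mathsf e\le MK_0$, we obtain
$$t_*\le\frac{CL}v\,\frac{bK_0}{\mathsf e^2}.$$
This contradicts the definition of $t_*$ when $C_0$ is large. Hence $T\le t_*\le r$. ∎

### Proof of Corollary 2

Take $M=s+1$ and $\nu=1$. At fixed mass, the hypotheses of Theorem 1(b) are open. Indeed $E$, $P$ and $K$ are continuous, and the left side of (1.2) is continuous in $(\rho,r)\in L^1\times(0,\infty)$. So it suffices to find one datum satisfying them.

Fix $1<s'<\min(s,1+\beta)$. There is a state of mass at most $s'N_c$ with $U>K$. We can also arrange $P=0$:

- For (BS), replace $u$ by $|u|$.
- For (VP), symmetrize $f$ under $p\mapsto-p$.
- For (HFB), use (5.1) to start with $U\ge(1+c)K$, where $c>0$ is independent of small $\kappa$. Pass to the state $((\gamma+\bar\gamma)/2,0)$. This preserves $\rho$ and $K$. By Kato's inequality, it changes $U$ by at most $C\kappa K$.

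Smooth this state and truncate it in space (for (VP), also in $p$), keeping $U>K$ and $P=0$. Then concentrate it by a mass-preserving dilation until $E<-msN_c-2$.

Add the missing mass as a smooth state with $P=0$, supported in an annulus and dilated by a factor $\lambda\to\infty$. For large $\lambda$ the two supports are disjoint, so the sum is a state. It has $P=0$, $E<-1$ and bounded $K_0$, so $r$ stays bounded. The added mass in any ball of radius $r$ tends to zero. Hence (1.2) holds for large $\lambda$. ∎

For (HFB), this open set contains states with $\alpha\ne0$, because the states of a given mass form a convex set.

## 6. Regular solutions of the HFB equation

The pairing interaction has the same order as the kinetic energy. Persistence of the regularity needed for (2.2) therefore requires an argument.

Put $\mathsf p=(1-\Delta)^{1/2}$. Let $\mathcal Y$ be the Banach space of pairs $(\gamma,\alpha)$ with $\gamma=\gamma^*$, $\mathsf p\gamma\mathsf p$ trace class, and $\alpha\in H^1(\mathbb R^6)$ antisymmetric. In this section constants may depend on $m,\kappa,w$.

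**Proposition 6.** *Assume (1.1), and either $\kappa<3$ or $\alpha_0=0$. Each initial datum for (HFB) has a unique maximal solution in $C([0,T);\mathcal Y)$. It remains a state, conserves $N,E,P$, and satisfies (2.1) and (2.2). If $T<\infty$, then $\int_0^TK\,dt=\infty$.*

*Proof.* Put
$$W=H-\omega,\qquad\mathbb H=\omega_x+\omega_y+\kappa V(x-y),\qquad S=(\gamma_x+\gamma_y)\Pi .$$
Use the variable $\sigma=\gamma-\alpha\alpha^*$ in place of $\gamma$. This change of variables is a homeomorphism of $\mathcal Y$. The equations become
$$i\dot\sigma=[\omega+W,\sigma]+S\alpha^*-\alpha S^*,\qquad i\dot\alpha=\mathbb H\alpha+(W_x+W_y)\alpha-S.\tag{6.1}$$
By (2.7) and the Kato–Rellich theorem, $\mathbb H$ is self-adjoint on antisymmetric $H^1$ functions when $\kappa<3$. So the linear part of (6.1) generates a strongly continuous group on $\mathcal Y$. If $\alpha_0=0$, only the first equation is needed.

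*Estimates.* Suppose $\gamma\ge\alpha\alpha^*$, and put $k=\operatorname{Tr}\mathsf p\gamma$ and $D=\operatorname{Tr}\mathsf p^2\gamma$. By (1.1), $|V|\le C/|x|$ and $|\nabla V|\le C/|x|^2$. The Kato, Sobolev and Hardy–Littlewood–Sobolev inequalities give
$$\big\||x|^{-1}*\rho\big\|_\infty+\big\||x|^{-2}*\rho\big\|_3\le Ck,\qquad\|\sqrt\rho\|_6\le C\sqrt D .$$
Let $\rho_1(x)=\|\nabla_x\gamma^{1/2}(x,\cdot)\|_2^2$. Then $|\gamma(x,y)|^2\le\rho(x)\rho(y)$ and $|\nabla_x\gamma(x,y)|^2\le\rho_1(x)\rho(y)$.

If $g$ is a kernel with $gg^*\le\gamma$, the $L^2_y$ norms of $W_xg$ and $\nabla_xW_xg$ are therefore bounded, pointwise in $x$, by
$$C(|x|^{-1}*\rho)(\sqrt\rho+\sqrt{\rho_1})+C(|x|^{-2}*\rho)\sqrt\rho .$$
Together with Schur's test, this gives
$$\|W\|\le Ck,\qquad\|\mathsf p_xW_xg\|\le Ck\sqrt D.\tag{6.2}$$

Put $S_1=\gamma_x\Pi$. For each $y$ we have $\|\gamma^{1/2}|\cdot-y|^{-1/2}\|^2\le Ck$, and also $\||x-y|^{-1/2}\alpha\|^2\le Ck$. Hence
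$$\|\mathsf p_xS_1\|\le\|\mathsf p\gamma^{1/2}\|\,\|\gamma_x^{1/2}\Pi\|\le Ck\sqrt D.\tag{6.3}$$
By Hardy's inequality, $\nabla_y\Pi$ is $|x-y|^{-1}$ times a function of $L^2$ norm at most $C\|\alpha\|_{H^1}$. A second use of Hardy's inequality gives
$$\|\nabla_yS_1\|\le C\|\gamma\mathsf p\|\,\|\alpha\|_{H^1}.\tag{6.4}$$

*Local existence.* Split $\mathsf p\sigma\mathsf p$ into its positive and negative parts and use multilinearity. The same estimates then show that the nonlinear terms in (6.1) are bounded polynomial maps on $\mathcal Y$. Picard iteration gives a unique maximal solution, which continues as long as its $\mathcal Y$ norm is bounded. It is $C^1$ in the trace norm for $\gamma$ and in $L^2$ for $\alpha$.

The operator $F-\operatorname{diag}(\omega,-\omega)$ is bounded, self-adjoint and norm-continuous in time. So $\Gamma_t$ is a unitary conjugate of $\Gamma_0$, and $0\le\Gamma_t\le1$.

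*Balance laws.* We have $i\dot\gamma=[H,\gamma]+\Pi\alpha^*-\alpha\Pi^*$. For symmetric $O$ that is bounded from $H^1$ to $L^2$, it follows that
$$\frac d{dt}\langle O\rangle=\langle i[H,O]\rangle+2\operatorname{Im}(O_x\alpha,\Pi).\tag{6.5}$$
To justify this, replace $O$ by $1_{|p|\le n}O1_{|p|\le n}$, integrate in time, and let $n\to\infty$.

The exchange and pairing terms in (6.5) are $-2\kappa\operatorname{Im}(O_x\gamma,V\gamma)$ and $2\kappa\operatorname{Im}(O_x\alpha,V\alpha)$. They vanish for $O=\phi$, which gives (2.1).

For $O=A_Y$ and $g\in H^1(\mathbb R^6)$, integration by parts gives
$$2\operatorname{Im}(O_xg,Vg)=-\iint Y(x)\cdot\nabla V(x-y)\,|g|^2 .$$
Both sides are continuous on $H^1$ by Hardy's inequality. Adding the direct term and symmetrizing in $x,y$ gives (2.2). Constant $\phi$ and $Y$ give conservation of $N$ and $P$.

Finally, $E=\langle\omega\rangle+\frac12\langle W\rangle+\frac12(\alpha,\Pi)$. By (6.5) with $O=H$ frozen, the first two terms have derivative $2\operatorname{Im}(H_x\alpha,\Pi)$. By (6.1), the third has derivative $2\operatorname{Im}(\Pi,H_x\alpha)$. These cancel.

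*Continuation.* Since $0\le\sigma\le\gamma$, (2.7) shows that
$$\mathcal D=N+2\operatorname{Tr}(\omega\sigma\omega)+\|\mathbb H\alpha\|^2$$
is comparable to $D$. Its last two terms are invariant under the linear flow, so we may differentiate them in the interaction picture. By (6.2), the terms containing $W$ are $O(kD)$.

By antisymmetry, the terms containing $S$ equal
$$4\operatorname{Im}\big[(\omega_x\alpha,\omega_xS_1)+(\omega_y\alpha,\omega_yS_1)-(\mathbb H\alpha,\mathbb HS_1)\big].$$
Expanding $\mathbb H$, we rewrite this as
$$4\operatorname{Im}\big[(\omega_x\alpha,\omega_xS_1)-(\mathbb H\alpha,(\omega_x+\kappa V)S_1)-(\omega_y\alpha,\omega_xS_1)-(\Pi,\omega_y\gamma_x\Pi)\big].$$
The first three terms are $O(kD)$, by (6.3) and Hardy's inequality. The last inner product is finite by (6.4). It is real, because $\gamma_x$ commutes with the bounded spectral truncations of $\omega_y$. So it drops out.

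Hence $\dot{\mathcal D}\le C(N+K)\mathcal D$. By Gronwall's inequality, the solution continues past any finite $T$ with $\int_0^TK\,dt<\infty$. ∎
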